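\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Flattening CR singularities of codimension two]{A flattening theorem for degenerate and nondegenerate CR singularities of real codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V40, 32V25, 32S65, 15A21}
\keywords{CR singularities, holomorphic flattening, Levi-flat hypersurfaces, antilinear operators}

\begin{abstract}
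Motivated by the local Plateau problem for Levi-flat hypersurfaces, we consider real-analytic submanifolds of real codimension two in $\C^{n+1}$, $n\geq2$, that are nonminimal at their CR points. We determine all quadratic parts of a CR singularity that force such a submanifold to be holomorphically flattenable, and we do the same for real weighted homogeneous leading terms of any order. This settles the case in $\C^3$ left open in \cite{FH} and extends the flattening theorems of \cite{FH,HY1,HY2} to degenerate singularities. Using the canonical form of \cite{SZ} for self-adjoint antilinear operators, we also obtain smooth Levi-flat fillings of smooth submanifolds at a large class of nonelliptic CR singularities.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which CR singularities of a real-analytic submanifold $M\subset\C^{n+1}$ of real codimension two, $n\geq 2$, can be flattened as soon as the obvious necessary condition holds. The main results are Theorems \ref{quadratic theorem} and \ref{model theorem}. Recall that a point of $M$ is a CR singularity if the tangent space there is a complex hyperplane (we exclude the case where $M$ is a complex hypersurface). In suitable coordinates centered at this point, $M$ is a graph
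\begin{equation}\label{graph}
w=F(z,\bar z),\qquad z\in\C^n,\quad F(0)=0,\quad dF(0)=0.
\end{equation}
The germ $M$ is called \emph{flattenable} if a local biholomorphism maps it into $\C^n\times\R$ or, equivalently, if some holomorphic germ $h$ with $h(0)=0$ and $dh(0)\neq0$ is real on $M$. A flattenable germ is \emph{nowhere minimal}, that is, each of its CR points lies on a proper CR submanifold of the same CR dimension. The flattening problem asks when the converse holds.

The problem grew out of Bishop's study \cite{Bishop} of the hull of a real surface in $\C^2$. In higher dimensions it is the local part of the Plateau problem for Levi-flat hypersurfaces considered by Dolbeault, Tomassini, and Zaitsev \cite{DTZ}, because a flattened germ bounds a real-analytic Levi-flat hypersurface.

The earlier results concern \emph{nondegenerate} singularities, those for which the matrix $(F_{z_j\bar z_k}(0))$ is invertible. When this matrix is Hermitian and definite, Huang and Yin \cite{HY1,HY2} flattened $M$ formally if one Bishop invariant is not parabolic, and holomorphically if one is elliptic. Fang and Huang \cite{FH} then flattened all nondegenerate nowhere minimal germs except those in $\C^3$ with quadratic part
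\begin{equation}\label{FH case}
|z_1|^2-|z_2|^2+\lambda\left(z_1^2+z_2^2+\bar z_1^2+\bar z_2^2\right),\qquad \lambda\geq\tfrac12 .
\end{equation}
These convergence proofs attach analytic discs to elliptic slices of $M$, and \eqref{FH case} has no such slices. Lebl, Noell, and Ravisankar \cite[section 6]{LNR2} point out that the problem remains open both for \eqref{FH case} and for degenerate singularities. Under a rank condition they reduce it to finding a suitable real CR function. See also the recent survey \cite{GS}. Theorem \ref{quadratic theorem} decides the problem for every quadratic part, and Theorem \ref{model theorem} treats singularities whose quadratic part may vanish altogether.

Sykes and Zelenko \cite{SZ} encode a Hermitian form and a symmetric form in one self-adjoint antilinear operator $A$, decompose the space by means of the linear operator $A^2$, and recover real structures from the factorization $A^2-\lambda^2I=(A-\lambda I)(A+\lambda I)$. In section \ref{operators section} we apply this to the quadratic part of $F$, and use a similar operator on spaces of CR polynomials to write an explicit normalization of $\Im F$. As in \cite{HY2}, the task is then to show that the normalized imaginary part vanishes. This needs two further arguments, both given in section \ref{main section}. We solve the linearized problem in rational functions and exclude the poles geometrically, which replaces the coefficient computations of \cite{FH,HY2}. We then deduce convergence from the Levi form at the CR points, so that no discs are needed.

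In section \ref{smooth section} we turn to smooth submanifolds, for which smooth Levi-flat fillings were constructed at elliptic singularities in \cite{FHYZ}. Theorem \ref{smooth theorem} gives fillings without ellipticity, under conditions that are read off from the canonical form of \cite{SZ}. That theorem does not cover all nondegenerate smooth singularities; see Remark \ref{spiral remark}.

\section{The Flattening Theorems}

We regard $\zeta=\bar z$ as an independent variable, write $\partial$ and $\db$ for the differentials in $z$ and $\zeta$, and set $\bar f(z,\zeta):=\overline{f(\bar\zeta,\bar z)}$. We call $f$ \emph{real} if $\bar f=f$, and we put $G:=\bar F$. With $z$ as a coordinate on $M$, the CR points are those where $\db F\neq0$. There the complex tangent spaces of types $(1,0)$ and $(0,1)$ are spanned by
\[
X_{jk}=G_{z_k}\partial_{z_j}-G_{z_j}\partial_{z_k}\quad\mbox{ and }\quad Y_{jk}=F_{\zeta_k}\partial_{\zeta_j}-F_{\zeta_j}\partial_{\zeta_k}
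\]
respectively. The letters $X$ and $Y$ always denote fields from these two families. A function $f$ is \emph{CR} if all $Y$ annihilate it, that is, if $\db f\wedge\db F=0$. If $M$ is nowhere minimal then
\begin{equation}\label{nonminimal}
\mbox{any $2n$ of the fields $X$, $Y$ and their iterated brackets are linearly dependent.}
\end{equation}
For real-analytic $M$ the converse holds by Nagano's theorem (see \cite[chapter III]{BER}). In particular, a real-analytic germ with a nonconstant real-analytic real CR function is nowhere minimal.

For $X=\sum x_j\partial_{z_j}$ and $Y=\sum y_k\partial_{\zeta_k}$, let $\Lambda(f)=\Lambda_{X,Y}(f):=\sum f_{z_j\zeta_k}x_jy_k$. The forms $\db F$ and $\partial G$ annihilate $X$ and $Y$, and hence
\begin{equation}\label{Levi}
(a\,\db F+b\,\partial G)([X,Y])=b\Lambda(G)-a\Lambda(F).
\end{equation}
We call $M$ \emph{Levi-flat} if $\Lambda(F)=0$ for all pairs $(X,Y)$. By conjugation, this is equivalent to $\Lambda(G)=0$ for all pairs.

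Two quadratic polynomials in $(z,\bar z)$ are \emph{equivalent} if one is obtained from the other by a complex linear change of $z$, multiplication by a nonzero constant, and addition of a holomorphic quadratic form. All three operations are induced by changes of the coordinates $(z,w)$.

\begin{theorem}\label{quadratic theorem}
Let $n\geq2$ and let $Q$ be a homogeneous quadratic polynomial in $(z,\bar z)$. Every nowhere minimal real-analytic germ \eqref{graph} with quadratic part $Q$ is flattenable if and only if $Q$ is not equivalent to one of the following:
\begin{enumerate}
\item[(a)] a quadratic form in $\bar z$ alone, possibly zero;
\item[(b)] $|z_1|^2+\lambda\bar z_1^2$ with $\lambda\geq0$;
\item[(c)] $z_1\bar z_2$, \ $z_1\bar z_2+\bar z_2^2$, \ or \ $z_1\bar z_2+\bar z_1\bar z_2$.
\end{enumerate}
In particular, if $(F_{z_j\bar z_k}(0))$ has rank at least two, as in \eqref{FH case}, then $M$ is flattenable if and only if it is nowhere minimal.
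\end{theorem}

We will deduce this from a result on leading terms of any order. Give each $z_j$ a positive integer weight, give $\zeta_j$ the same weight, and let $\delta_\tau$ be the corresponding dilations. From now on, homogeneous means weighted homogeneous. A \emph{model} is a homogeneous polynomial $P(z,\zeta)$ without linear terms such that $\db P\neq0$; we identify it with the submanifold $w=P$. Its weight is denoted by $p$ and is also assigned to $w$. A germ \eqref{graph} is a \emph{perturbation} of $P$ if all Taylor terms of $F-P$ have weight greater than $p$.

We call $P$ \emph{decomposable} if $P=\Phi(z,v)$ for some $\Phi\in\C[z,w]$ and some homogeneous polynomial $v(z,\zeta)$ of weight less than $p$. In that case the nonconstant polynomial $\Phi_w(z,v)$ divides every $P_{\zeta_j}$. So $P$ is indecomposable whenever these derivatives have no common factor, as for $|z_1|^{2a}\pm|z_2|^{2b}$.

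\begin{theorem}\label{model theorem}
Let $n\geq2$ and let $P$ be a real model. Every nowhere minimal real-analytic perturbation of $P$ is flattenable if and only if $P$ is indecomposable and $\partial\db P\neq0$.
\end{theorem}
\begin{proof}
Sufficiency follows from Propositions \ref{formal prop} and \ref{convergence prop}, and necessity from Proposition \ref{counterexample prop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadratic theorem}]
Let all $z_j$ have weight one. Suppose that $Q$ is not equivalent to a polynomial on the list and is the quadratic part of a nowhere minimal germ. If $Q$ were decomposable then, up to holomorphic terms, it would equal $\bar l(k+\kappa\bar l)$ for linear forms $k(z),l(z)$ and a constant $\kappa$. According to whether $k$ is zero, a nonzero multiple of $l$, or independent of $l$, this is equivalent to (a), to (b), or to one of the first two polynomials in (c). Hence $Q$ is indecomposable, and $\partial\db Q\neq0$. Applying \eqref{nonminimal} to $\tau^{-2}F(\tau z,\tau\zeta)$ and letting $\tau\to0$ shows that $Q$ satisfies \eqref{nonminimal}. By Proposition \ref{Hermitian prop} we can take $Q$ real, and Theorem \ref{model theorem} applies.

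Conversely, the nonzero polynomials in (a) and (b) are equivalent to real models for which Theorem \ref{model theorem} gives counterexamples. For $Q=0$, apply that theorem to $P=|z|^4$. The three quadrics in (c) carry the real CR functions $|z_2|^2$, $|z_2|^2$, and $(z_1+\bar z_1)|z_2|^2$, so they are nowhere minimal. They are not flattenable, because no nonzero multiple of $z_1\bar z_2$ is real.
\end{proof}

\section{Relation to Self-Adjoint Antilinear Operators}\label{operators section}

Let $\ell$ be a nondegenerate Hermitian form, linear in its first argument. Following \cite{SZ}, we write a symmetric bilinear form as $\ell'(v,v')=\ell(v',Av)$, where $A$ is antilinear and self-adjoint in the sense that $\ell(Av,v')=\ell(Av',v)$. The identity $2v=(v+Av)+(v-Av)$ gives the simplest case of \cite[Lemma 4.2]{SZ}, namely
\begin{equation}\label{splitting}
\ker(A^2-I)=\ker(A-I)\oplus\ker(A+I),\qquad \ker(A+I)=i\ker(A-I).
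\end{equation}

Such an operator first arises from the quadratic part of $F$. A real quadratic polynomial with Hermitian part $\ell$ has the form $\ell(z,z)+\Re\ell'(z,z)$, so
\begin{equation}\label{Q and A}
Q(z)=\Re\ell\bigl(z,(I+A)z\bigr)\quad\mbox{ and }\quad \partial Q|_z(v)=\ell\bigl(v,(I+A)z\bigr).
\end{equation}

\begin{remark}\label{SZ remark}
Let $S_k$ be the $k\times k$ matrix with ones on the antidiagonal and zeros elsewhere, and let $J_{\lambda,k}$ be the upper triangular Jordan block. By \cite[Theorem 2.2]{SZ}, there is a basis in which $\ell$ and $A$ are block diagonal, with pairs of blocks
\[
(\epsilon S_k,\ J_{\lambda,k}),\ \ \lambda\geq0,\qquad\mbox{ or }\qquad \left(\epsilon S_{2k},\ \begin{pmatrix}0&J_{\lambda^2,k}\\ I_k&0\end{pmatrix}\right),\ \ \lambda\notin\R,
\]
where $\epsilon=\pm1$. Thus, by Theorem \ref{quadratic theorem}, every nondegenerate nowhere minimal real-analytic germ is biholomorphic to one with $F$ real and with quadratic part \eqref{Q and A} built from these blocks. The family \eqref{FH case} corresponds to two $1\times1$ blocks with opposite signs and the same eigenvalue $2\lambda\geq1$.
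\end{remark}

Let $\nu$ be the sum of the signs $\epsilon$ over the blocks with $k$ odd and $0\leq\lambda<1$. For positive definite $\ell$, this is the number of elliptic Bishop invariants.

\begin{lemma}\label{index lemma}
The real quadratic form $Q$ on $\R^{2n}$ is nondegenerate if and only if $1$ is not an eigenvalue of $A^2$. In that case its Morse index is $n-\nu$.
\end{lemma}
\begin{proof}
The kernel of $Q$ is $\ker(I+A)$, so the first claim follows from \eqref{splitting}. On a block with $\lambda\geq0$, writing $z=x+iy$ gives
\[
Q=\epsilon\,x^TS_k(I+J_{\lambda,k})x+\epsilon\,y^TS_k(I-J_{\lambda,k})y .
\]
Deforming the nilpotent part of $J_{\lambda,k}$ to zero keeps this form nondegenerate. Its signature (positive minus negative squares) is therefore $2\epsilon$ if $k$ is odd and $\lambda<1$, and is zero otherwise. On a block with $\lambda\notin\R$, the operator $A^2$ has no positive eigenvalue, so $I+tA$ is invertible for $0\leq t\leq1$. There $Q$ has twice the signature of $\epsilon S_{2k}$, which is zero. The total signature is $2\nu$.
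\end{proof}

A second operator normalizes the higher order terms. Let $P$ be a real model. Give the polynomials in $(z,\zeta)$ that are homogeneous of weight $m$ the Hermitian form $\ell_m$ for which the monomials are orthonormal. Let $W_m$ be the subspace of those lying in $\C[z,P]$, and let $\Pi$ be the orthogonal projection onto $W_m$. The bilinear form $\ell_m(f,\bar g)$ on $W_m$ is symmetric, and its operator is
\[
A_mf=\Pi\bar f,
\]
a polynomial analogue of the classical Friedrichs operator.

\begin{lemma}\label{normalization lemma}
For every smooth perturbation of $P$ there is a formal series $h(z,w)$, equal to $w$ modulo terms of weight greater than $p$, such that for each $m$ the weight $m$ component of $\Im h(z,F)$ is orthogonal to $W_m$.
\end{lemma}
\begin{proof}
Since $A_m^2$ is linear and self-adjoint, $W_m$ is the sum of the $A_m$-invariant spaces $K=\ker(A_m^2-I)$ and $K^\perp$. The fixed vectors of $A_m$ are exactly the real elements of $W_m$, because $\Pi$ shortens every vector outside $W_m$. By \eqref{splitting}, $K$ has an orthonormal basis of real polynomials. So, for a real $E$ of weight $m$, we have $\Pi E=y+y'$ with $A_my=y$ and $y'\in K^\perp$. The element
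\[
e:=-iy+(A_m+I)(A_m^2-I)^{-1}(2iy'),
\]
with the inverse taken on $K^\perp$, satisfies $(A_m-I)e=2i\Pi E$. That is, $\Pi(E+\Im e)=0$.

Take for $E$ the weight $m$ component of $\Im F$, where $m>p$, and write $e=e(z,P)$. The substitution $w\mapsto w+e(z,w)$ replaces $E$ by $E+\Im e$ and preserves the terms of lower weight. Composing these substitutions for $m=p+1,p+2,\ldots$ gives $h$.
\end{proof}

\section{Flattening Perturbations of a Model}\label{main section}

In this section we prove the propositions from which Theorems \ref{quadratic theorem} and \ref{model theorem} were deduced. Condition \eqref{nonminimal} enters through the following lemma, in which $\mathbb K$ is either $\C(z,\zeta)$ or the field $\C(z,\zeta)((\tau))$ of Laurent series in a parameter.

\begin{lemma}\label{r lemma}
Suppose that $F,G\in\mathbb K$ satisfy \eqref{nonminimal}, that some $\Lambda(F)$ is nonzero, and that some $\Lambda(G)$ is nonzero. Then there is a nonzero $r\in\mathbb K$ such that, for all $X$, $Y$, and $j$,
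\[
\Lambda(F)=r\Lambda(G),\qquad Y(rG_{z_j}-F_{z_j})=0,\qquad X(r^{-1}F_{\zeta_j}-G_{\zeta_j})=0 .
\]
\end{lemma}
\begin{proof}
The fields $X$ and $Y$ span the common kernel of $\db F$ and $\partial G$, which has dimension $2n-2$ over $\mathbb K$. By \eqref{nonminimal} and \eqref{Levi}, adding their iterated brackets gives an involutive space of dimension exactly $2n-1$. Its annihilator is spanned by a form $a\,\db F+b\,\partial G$ with $a\Lambda(F)=b\Lambda(G)$ for all pairs, so $a,b\neq0$. Put $r=b/a$ and
\[
\omega:=\db F+r\,\partial G=dF+\sum_j(rG_{z_j}-F_{z_j})\,dz_j .
\]
By involutivity, the Lie derivative $\mathcal L_Y\omega=\sum_j Y(rG_{z_j}-F_{z_j})\,dz_j$ is a multiple of $\omega$. It contains no $d\zeta_k$, so it is zero. The last identity follows in the same way from $r^{-1}\omega$.
\end{proof}

\subsection{Treating CR Functions on a Model}
In this subsection and the next, $X$, $Y$, and the term CR refer to a model $P$. For quadrics, part (c) of the following lemma recovers the polynomial extension theorem of \cite{LNR2}.

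\begin{lemma}\label{generator lemma}
There is a homogeneous polynomial $u(z,\zeta)$ of weight at most $p$ such that
\begin{enumerate}
\item[(a)] the rational CR functions form the field $\C(z,u)$;
\item[(b)] the set $B$ of those $z$ for which $u(z,\cdot)$ is constant has codimension at least two, and polynomials in $\C[z,w]$ with no common factor have no common factor after the substitution $w=u$;
\item[(c)] the CR polynomials form the ring $\C[z,u]$.
\end{enumerate}
The model is indecomposable if and only if $u$ has weight $p$, and then one can take $u=P$.
\end{lemma}
\begin{proof}
Let $\mathbb F=\C(z)$. By the Jacobian criterion, the rational CR functions form a field of transcendence degree one over $\mathbb F$, and it contains $P$. By theorems of Gordan and Noether \cite[section 1.2]{Schinzel}, a field between $\mathbb F$ and $\mathbb F(\zeta)$ that has transcendence degree one and contains a nonconstant polynomial equals $\mathbb F(u)$ for some $u\in\mathbb F[\zeta]$. This gives (a).

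We can arrange that $u(z,0)=0$ and that the coefficients of $u$ are polynomials in $z$ with no common factor. Then $B$ has codimension at least two. Outside $B\times\C^n$ the fibers of the map $(z,u)$ have dimension $n-1$. So the preimage of an algebraic set of codimension at least two has codimension at least two, which proves (b). Part (c) follows by applying (b) to the numerator and denominator of a reduced fraction.

Dilations preserve $\C[z]$ and $\C[z,u]$, so $\delta_\tau^*u=c_\tau u+b_\tau(z)$ with $c_\tau$ constant. Setting $\zeta=0$ gives $b_\tau=0$, and hence $u$ is homogeneous. Since $P\in\C[z,u]$, either $u$ has weight less than $p$ and $P$ is decomposable, or $P=cu+P(z,0)$. In the second case every CR polynomial of weight less than $p$ lies in $\C[z]$. Then $P$ is indecomposable, because $P=\Phi(z,v)$ forces $v$ to be CR and to depend on $\zeta$.
\end{proof}

\begin{lemma}\label{nonflat lemma}
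If $P$ is indecomposable and $\partial\db P\neq0$, then $\db P$ is not proportional to a rational $1$-form in $\zeta$ alone, and the model is not Levi-flat.
\end{lemma}
\begin{proof}
Write $P=\sum P_\gamma(\zeta)z^\gamma$. If $\db P$ were proportional to a form in $\zeta$ alone, then so would be each $dP_\gamma$, and each $P_\gamma$ would be CR. But some $P_\gamma$ with $\gamma\neq0$ is nonconstant, and its weight is less than $p$. This contradicts Lemma \ref{generator lemma}.

Suppose that the model is Levi-flat, and let $G=\bar P$. Since $\Lambda_{X_{jk},Y}(G)=G_{z_k}YG_{z_j}-G_{z_j}YG_{z_k}$, the ratios of the $G_{z_j}$ are CR. Hence $\partial G=g\sum c_j(z,P)\,dz_j$, where the $c_j\in\C[z,w]$ have no common factor. By Lemma \ref{generator lemma}(b), $g$ is a polynomial. Each nonzero $c_j(z,P)$ thus divides $G_{z_j}$, has weight less than $p$, and lies in $\C[z]$. After conjugation this contradicts the first claim.
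\end{proof}

\subsection{Treating the Linearized Problem}
Here $P$ is real and indecomposable with $\partial\db P\neq0$, and the goal is Proposition \ref{linear prop}. Since $P$ is real, every statement has a counterpart with $z$ and $\zeta$ exchanged.

\begin{lemma}\label{moving lemma}
Let $\Gamma\subset\C^n$ be an irreducible algebraic hypersurface and let $0\neq\Psi\in\C[\zeta]$. Let $t\in\C$, and assume that $t\neq0$ or $P(z,0)\not\equiv0$. If $\Psi$ vanishes on $\{\zeta:P(z,\zeta)=t\}$ for generic $z\in\Gamma$, then $0\in\Gamma$.
\end{lemma}
\begin{proof}
For generic $z\in\Gamma$, the polynomials $P(z,\cdot)-t$ are nonzero, have bounded degree, and have only irreducible factors that divide $\Psi$. So they lie on finitely many lines in $\C[\zeta]$. As $\Gamma$ is irreducible, there is a single polynomial $\Phi$ with
\[
P(z,\zeta)-t=\kappa(z)\Phi(\zeta)\qquad\forall\, z\in\Gamma,\ \zeta\in\C^n .
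\]
The function $\kappa$ is constant. If $P(z,0)\equiv0$, this follows by setting $\zeta=0$. Otherwise $P(0,\zeta)\not\equiv0$, and it follows because $P(0,\zeta)$ is the component of weight $p$ in $\zeta$ of the left side.

Thus the coefficients of $P$, viewed as a polynomial in $\zeta$, are constant on $\Gamma$. Being homogeneous, they are constant on every dilate of $\Gamma$. If $0\notin\Gamma$, then $\Gamma$ is not invariant under dilations and its dilates fill a Zariski dense set. The differentials of the coefficients are then pairwise proportional, so $\partial P$ is proportional to a form in $z$ alone. This contradicts Lemma \ref{nonflat lemma}.
\end{proof}

\begin{proposition}\label{linear prop}
Let $E$ be a homogeneous polynomial of weight $m>0$, and let $s$ be a homogeneous rational function of weight $m-p$ such that
\begin{equation}\label{linearized}
Y(E_{z_j}-sP_{z_j})=0\quad\mbox{ and }\quad X(E_{\zeta_j}-sP_{\zeta_j})=0\qquad\forall\, X,Y,j.
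\end{equation}
Then $E\in W_m+\overline{W_m}$.
\end{proposition}
\begin{proof}
By Lemma \ref{generator lemma}(a),
\begin{equation}\label{dE}
dE=s\,dP+\sum_j\alpha_j(z,P)\,dz_j+\sum_j\alpha_j'(\zeta,P)\,d\zeta_j
\end{equation}
with homogeneous rational functions $\alpha_j$ and $\alpha_j'$. We first show that these have poles only along $w=0$.

The hypersurface $V=\{P=1\}\subset\C^{2n}$ is smooth by Euler's identity. No nonzero homogeneous polynomial vanishes on a component of $V$, so \eqref{dE} can be restricted to $V$. This gives
\begin{equation}\label{dE on V}
dE=\alpha+\alpha'\ \mbox{ on }V,\qquad \alpha:=\sum\alpha_j(z,1)\,dz_j,\quad \alpha':=\sum\alpha_j'(\zeta,1)\,d\zeta_j .
\end{equation}
Suppose that $\alpha$ has a pole along an irreducible hypersurface $\Gamma\subset\C^n$. Since $\Gamma\not\subset B$, the set $V\cap(\Gamma\times\C^n)$ has components that dominate $\Gamma$. They have dimension $2n-2$ and cover the fiber over a generic point of $\Gamma$. Let $Z$ be one of them. Near a generic point of $Z$, in suitable local coordinates on $V$ and $\C^n$, the projection to the $z$-space is
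\[
(x_1,\ldots,x_{2n-1})\mapsto(x_1^k,x_2,\ldots,x_n),\qquad k\geq1,
\]
where $Z$ and $\Gamma$ are the zero sets of the first coordinates. It follows that the pullback of $\alpha$ has a pole along $Z$. By \eqref{dE on V}, so does the pullback of $\alpha'$. Hence $Z\subset\Gamma\times\Gamma'$ for a component $\Gamma'$ of the polar set of $\alpha'$, and comparing dimensions gives
\[
\Gamma\times\Gamma'=Z\subset V.
\]
As this holds for every such $Z$, the set $\{\zeta:P(z,\zeta)=1\}$ lies in the polar set of $\alpha'$ for generic $z\in\Gamma$. Lemma \ref{moving lemma} gives $0\in\Gamma$. The same argument starting from $\Gamma'$ gives $0\in\Gamma'$. Then $(0,0)\in V$, which is false. So $\alpha$ is polynomial, and by symmetry so is $\alpha'$. By homogeneity, $\alpha_j\in\C[z,w,w^{-1}]$ and $\alpha_j'\in\C[\zeta,w,w^{-1}]$.

Next we integrate \eqref{dE}. Let $d_z$ denote the differential in $z$ with $w$ held fixed. Differentiate \eqref{dE}, take the wedge product with $dP$, and keep the part of type $(2,1)$. The result is $d_z\bigl(\sum\alpha_jdz_j\bigr)\wedge\db P=0$, so $\sum\alpha_jdz_j$ is $d_z$-closed. Hence $\alpha_j=e_{z_j}$ for some $e\in\C[z,w,w^{-1}]$ homogeneous of weight $m$, and likewise $\alpha'_j=e'_{\zeta_j}$. The function $T=E-e(z,P)-e'(\zeta,P)$ satisfies $dT\wedge dP=0$. So $T$ is CR, say $T=T_0(z,P)$, and $d_zT_0\wedge\db P=0$. Thus $T_0$ is a homogeneous rational function of $w$ alone and can be absorbed into $e$. Clearing denominators and renaming, we obtain
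\[
P^kE=e(z,P)+e'(\zeta,P)
\]
with $k\geq0$ and homogeneous polynomials $e,e'$ of weight $m+kp$.

Choose $k$ minimal and suppose that $k>0$. Then $f(z):=e(z,0)$ and $f'(\zeta):=e'(\zeta,0)$ are not both zero, say $f\neq0$, and $P$ divides $f(z)+f'(\zeta)$. Setting $\zeta=0$ shows that $P(z,0)\not\equiv0$. Let $\Gamma$ be a component of $\{f=1\}$. Lemma \ref{moving lemma} with $t=0$ and $\Psi=1+f'$ gives $0\in\Gamma$, although $f(0)=0$. Therefore $k=0$.
\end{proof}

\subsection{Treating Formal Flattening and Convergence}
We call $M$ \emph{formally flattenable} if $h(z,F)$ is real for a formal series $h$ with $h(0)=0$ and $dh(0)\neq0$. The linear part of $h(z,F)$ is then both holomorphic and real, so $dh(0)$ is a nonzero multiple of $dw$.

\begin{proposition}\label{formal prop}
Let $P$ be a real indecomposable model with $\partial\db P\neq0$, and let $M$ be a smooth nowhere minimal perturbation of $P$. Then $M$ is not Levi-flat, and it is formally flattened by the series $h$ of Lemma \ref{normalization lemma}.
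\end{proposition}
\begin{proof}
Write $\Lambda^0$ for the operators $\Lambda$ of the model. By Lemma \ref{nonflat lemma}, we can fix a pair with $\Lambda^0(P)\neq0$. This is the leading term of the corresponding $\Lambda(F)$, so $M$ is not Levi-flat.

Replace $F$ by the formal series $h(z,F)$. This multiplies the fields $X$ and $Y$ by units, so \eqref{nonminimal} still holds. Suppose that $\Im F\neq0$, and let $E$ be its lowest component, of weight $m>p$. We apply Lemma \ref{r lemma} to
\[
F^\tau=\tau^{-p}\delta_\tau^*F\quad\mbox{ and }\quad G^\tau=\tau^{-p}\delta_\tau^*G.
\]
Both are $P+O(\tau)$, and $F^\tau-G^\tau=2i\tau^{m-p}E+\cdots$, where dots denote higher powers of $\tau$. With $s=\Lambda^0(E)/\Lambda^0(P)$, we get $r=1+2i\tau^{m-p}s+\cdots$, and hence
\begin{align*}
rG^\tau_{z_j}-F^\tau_{z_j}&=-2i\tau^{m-p}(E_{z_j}-sP_{z_j})+\cdots,\\
r^{-1}F^\tau_{\zeta_j}-G^\tau_{\zeta_j}&=2i\tau^{m-p}(E_{\zeta_j}-sP_{\zeta_j})+\cdots .
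\end{align*}
The lowest terms in $\tau$ of the last two identities of Lemma \ref{r lemma} are therefore \eqref{linearized}, and $E\in W_m+\overline{W_m}$. But $E$ is orthogonal to $W_m$ and, being real, also to $\overline{W_m}$. So $E=0$, a contradiction.
\end{proof}

The next proposition makes no assumption on leading terms. It uses the following theorem of Gabrielov, for which see \cite{EH}. If $\varphi:(\C^a,0)\to(\C^b,0)$ is holomorphic of generic rank $b$, and $f$ is a formal series such that $f\circ\varphi$ converges, then $f$ converges.

\begin{proposition}\label{convergence prop}
A real-analytic germ \eqref{graph} that is formally flattenable and not Levi-flat is flattenable.
\end{proposition}
\begin{proof}
Let $\rho=h(z,F)$ be real, and let $a$ be the unit $h_w(z,F)$. Then $\db\rho=a\,\db F$ and, by conjugation, $\partial\rho=\bar a\,\partial G$. All $X$ and $Y$ annihilate $\rho$, so their brackets do too. With $r=\bar a/a$, formula \eqref{Levi} and the chain rule for $\partial\rho$ give
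\begin{equation}\label{formal r}
\Lambda(F)=r\Lambda(G)\quad\mbox{ and }\quad \frac{h_{z_j}}{h_w}(z,F)=rG_{z_j}-F_{z_j}.
\end{equation}
Some $\Lambda(G)$ is nonzero, so the formal power series $r$ is a quotient of convergent ones and hence converges. The map $(z,F)$ has generic rank $n+1$, so each $h_{z_j}/h_w$ converges as well.

Thus $dh/h_w$ is a holomorphic, nonvanishing, integrable $1$-form on $(\C^{n+1},0)$. By the Frobenius theorem it has a holomorphic first integral $g$ with $g(0)=0$ and $g_w(0)\neq0$. Then $h=\phi(g)$ for an invertible formal series $\phi$ in one variable. Let $g_1=g(z,F)$. Since $\phi(g_1)$ is real, $\bar g_1=\psi(g_1)$ with $\psi=\bar\phi^{-1}\circ\phi$, and $\psi$ converges because $g_1$ is nonconstant. For each $\mu\in\C$, the holomorphic function $\mu g+\bar\mu\,\psi(g)$ is real on $M$. Its differential at $0$ is nonzero for $\mu=1$ or for $\mu=i$.
\end{proof}

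\begin{remark}
The Levi form cannot be left out of Proposition \ref{convergence prop}. Moser and Webster \cite{MW} found surfaces in $\C^2$ that can be flattened formally but not holomorphically, and their products with $\C^{n-1}$ are Levi-flat germs with the same property.
\end{remark}

\subsection{Treating Decomposable and Pluriharmonic Models}

\begin{proposition}\label{counterexample prop}
If a real model $P$ is decomposable or satisfies $\partial\db P=0$, then it has a nowhere minimal real-analytic perturbation that is not flattenable.
\end{proposition}
\begin{proof}
Suppose that $P$ is decomposable, so the polynomial $u$ of Lemma \ref{generator lemma} has weight $p'<p$. Consider the graded rings $\mathcal C=\C[z,u]$, $\mathcal W=\C[z,P]$, and $\mathcal J=\mathcal C\cap\overline{\mathcal C}$. For some $c>0$, the parts of $\mathcal C$ and $\mathcal W$ of weight at most $N$ have dimensions asymptotic to $cN^{n+1}/p'$ and $cN^{n+1}/p$. Elements of $\mathcal J$ are annihilated by all fields $X$ and $Y$ of the model, which span a space of dimension $2n-2$ at a generic point. Restriction to an affine $2$-plane transversal to this space is therefore injective on $\mathcal J$, and the corresponding dimension for $\mathcal J$ is $O(N^2)$. Since $n\geq2$, there are homogeneous elements $\chi\in\mathcal C\setminus(\mathcal W+\mathcal J)$ of arbitrarily large weight $m$.

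For large $m$, the germ $w=P+\chi$ is a perturbation of $P$. It is nowhere minimal because $P$ is a real CR function on it. Suppose that $h$ flattens it, and let $h_m$ be the weight $m$ component of $h$. The weight $m$ component of $h(z,P+\chi)$ is $h_w(0)\chi+h_m(z,P)$. It is real and lies in $\mathcal C$, hence in $\mathcal J$. This contradicts the choice of $\chi$.

Now suppose that $P=f+\bar f$ with $f$ holomorphic, and take $F=f+\bar fe^{|z|^2}$. The function $H=f\cdot(w-f)$ restricts to the real function $\rho=|f|^2e^{|z|^2}$, so $M$ is nowhere minimal. At generic points, the fields $X$ and $Y$ span the complex tangent spaces of the level sets of $\rho$ in $\C^n$. These level sets are strictly pseudoconvex, because $\log\rho$ is strictly plurisubharmonic where $f\neq0$. So $X$, $Y$, and $[X,Y]$ span $\ker d\rho$. If $h$ flattens $M$, it follows that $d(h(z,F))\wedge d\rho=0$. Since $(z,F)$ has generic rank $n+1$, we get $dh\wedge dH=0$. Thus $H$ is a function of $h$, and its zero set near $0$ is the smooth hypersurface $\{h=0\}$. But this zero set is $\{f=0\}\cup\{w=f\}$, which is reducible.
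\end{proof}

\subsection{Treating Non-Hermitian Quadratic Parts}
The following proposition concerns a question of Zaitsev. Fang and Huang \cite{FH} proved it by a different method for $n=2$ and for nondegenerate $Q$, and the examples in Theorem \ref{quadratic theorem}(c) appear in their paper.

\begin{proposition}\label{Hermitian prop}
Let $Q$ be an indecomposable quadratic model with $\partial\db Q\neq0$ that satisfies \eqref{nonminimal}. Then $Q$ is equivalent to a real polynomial or to $z_1\bar z_2+\bar z_1\bar z_2$.
\end{proposition}
\begin{proof}
Removing holomorphic terms, write $Q=\beta(z,\zeta)+\bar\sigma(\zeta)$ and $G=\bar\beta(z,\zeta)+\sigma(z)$, with $\beta\neq0$ bilinear. If $\bar\beta/\beta$ is constant, then a nonzero multiple of $\beta$ is real and we are done. Assume that it is not constant. Then it is not a function of $\zeta$ alone either, since conjugation would make it a function of $z$ alone as well.

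By Lemma \ref{nonflat lemma}, we can apply Lemma \ref{r lemma}. Conjugating $\Lambda(Q)=r\Lambda(G)$ gives $r\bar r=1$, and the $\Lambda(Q)$ and $\Lambda(G)$ are quadratic. So $r=\bar a/a$, where $a$ is homogeneous of degree at most two and coprime to $\bar a$. The linear forms $G_{z_j}$ have no common factor by Lemma \ref{nonflat lemma}, so $a$ is the least common denominator of the CR functions $rG_{z_j}-Q_{z_j}$. By Lemma \ref{generator lemma}(a) and (b), we have $a\in\C[z,Q]$ and
\begin{equation}\label{quadric eqn}
\bar a\,\bigl(\bar\beta(v,\zeta)+\sigma_v(z)\bigr)-a\,\beta(v,\zeta)\in\C[z,Q]\qquad\forall\, v\in\C^n,
\end{equation}
where $\sigma_v$ is the derivative of $\sigma$ along $v$.

If $a$ is constant, \eqref{quadric eqn} gives $\bar a\bar\beta=a\beta$, contrary to our assumption.

If $\deg a=2$, then $a=\mu Q+f(z)$. Cubic elements of $\C[z,Q]$ vanish at $z=0$, so $\bar f(\zeta)\bar\beta(v,\zeta)=\mu\bar\sigma(\zeta)\beta(v,\zeta)$. Our assumption forces $f=0$, and then $\mu\neq0$ and $\sigma=0$. Now cubic elements of $\C[z,Q]$ are at most linear in $\zeta$, so $\bar\mu\bar\beta(z,\zeta)\bar\beta(v,\zeta)=\mu\beta(z,\zeta)\beta(v,\zeta)$. Taking $v=z$ again contradicts the assumption.

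Hence $a=l(z)$ is linear. The expression in \eqref{quadric eqn} vanishes at $\zeta=0$, so it equals $\gamma(v)Q$ for a linear form $\gamma$. Setting $z=0$ gives $\bar l(\zeta)\bar\beta(v,\zeta)=\gamma(v)\bar\sigma(\zeta)$. Therefore $\sigma=lk$ and $\beta=k(z)\bar\gamma(\zeta)$ for a nonzero linear form $k$. The terms bilinear in $z$ and $\zeta$ now read
\[
\bar l\,\bigl(k(v)\,l+l(v)\,k\bigr)=\bar\gamma\,\bigl(k(v)\,l+\gamma(v)\,k\bigr).
\]
So $\gamma=\kappa l$ for a constant $\kappa$, and $Q=\bar l(\bar\kappa k+\bar k)$. Since $Q$ is indecomposable, $k$ and $l$ are independent. Comparing the coefficients of $l$ gives $\kappa=1$, and we take $z_1=k$ and $z_2=l$.
\end{proof}

\section{Levi-Flat Fillings of Smooth Submanifolds}\label{smooth section}

We finish with an application to $C^\infty$ germs. If such a germ is nowhere minimal and nondegenerate, then by \cite{FH}, or by Proposition \ref{Hermitian prop}, its quadratic part can be taken in the form \eqref{Q and A}. We use two known results.

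The first is due to Moussu \cite{Moussu} (see also \cite{Zung}). Let $\theta$ be a smooth real integrable $1$-form on $(\R^N,0)$, $N\geq4$, whose linear part is the differential of a nondegenerate quadratic form of index different from $2$ and $N-2$, and with $\theta(0)=0$. Then $\theta=g\,d\rho$ with $g$ and $\rho$ smooth and $g(0)\neq0$.

The second is \cite[Theorem 1.2]{LNR1}. Let $\rho=Q+O(|z|^3)$ be smooth and real, where $Q$ is a nondegenerate real quadratic form whose Hermitian part has at least two positive eigenvalues. Then every smooth CR function on $\{t=\rho\}\subset\C^n\times\R$ extends near $0$ to a smooth function on $\{t\geq\rho\}$ that is holomorphic in $z$.

\begin{theorem}\label{smooth theorem}
Let $M$ be a smooth nowhere minimal germ \eqref{graph} with $n\geq2$ and with quadratic part \eqref{Q and A}. Suppose that $\ell$ does not have signature $(1,1)$, that $1$ is not an eigenvalue of $A^2$, and that $|\nu|\neq n-2$. Then $M$ carries a smooth real CR function $\rho=Q+O(|z|^3)$, and near $0$ it bounds a Levi-flat hypersurface that is smooth up to the boundary.
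\end{theorem}
\begin{proof}
By \eqref{splitting}, $I+A$ is invertible. So, by \eqref{Q and A}, the fields $X$ of the model span at each $z\neq0$ the hyperplane $\ell$-orthogonal to $(I+A)z$. The numbers $\Lambda^0(Q)$ are the values of $\ell$ on pairs of these spanning vectors. A nondegenerate Hermitian form can vanish on a hyperplane only in signature $(1,1)$. By homogeneity, and because $F-Q=O(|z|^3)$, we conclude that
\begin{equation}\label{Levi bound}
\sum_{X,Y}|\Lambda(G)|^2\geq c|z|^4
\end{equation}
near $0$, for some $c>0$. As in Lemma \ref{r lemma}, on a punctured neighborhood of $0$ the fields $X$, $Y$ and their brackets span an involutive distribution of corank one. It is the kernel of $\omega=\db F+r\,\partial G$, where $\Lambda(F)=r\Lambda(G)$ for all pairs. The distribution is invariant under conjugation, so $|r|=1$.

By Proposition \ref{formal prop} and \eqref{formal r}, there is a formal series with constant term $1$ that solves the same equations as $r$. Let $r_0$ be a smooth function with this Taylor series. Then
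\[
r-r_0=\frac{\sum\bigl(\Lambda(F)-r_0\Lambda(G)\bigr)\overline{\Lambda(G)}}{\sum|\Lambda(G)|^2}.
\]
The numerator vanishes to infinite order at $0$. By \eqref{Levi bound}, $r$ extends smoothly across $0$ with $r(0)=1$.

The form $r^{-1/2}\omega$ is thus smooth, real, and integrable, with linear part $dQ$. By Lemma \ref{index lemma}, $Q$ is nondegenerate of index $n-\nu\notin\{2,2n-2\}$. Moussu's theorem gives $r^{-1/2}\omega=g\,d\rho$. Normalizing $g(0)=1$ and $\rho(0)=0$, we have $\rho=Q+O(|z|^3)$ and
\[
\db F=r^{1/2}g\,\db\rho .
\]
So $\rho$ is a CR function on $M$, and $F$ is a CR function on $\{t=\rho\}$.

Replacing $w$ by $-w$ if necessary, we can assume that $\ell$ has at least two positive eigenvalues. Let $\widetilde F(z,t)$ be the extension of $F$ to $\{t\geq\rho\}$. Its Taylor series at $0$ involves only $z$ and $t$, so comparing the terms $z_j\bar z_k$ in $\widetilde F(z,\rho)=F$ gives $\widetilde F_t(0)=1$. Hence $(z,t)\mapsto(z,\widetilde F(z,t))$ is a smooth embedding of $\{t\geq\rho\}$ near $0$. It maps the boundary onto $M$ and the slices $t=\mathrm{const}$ to complex hypersurfaces.
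\end{proof}

For definite $\ell$, the hypotheses say that no Bishop invariant is parabolic and that the number of hyperbolic ones is not two.

\begin{remark}\label{spiral remark}
The condition on $\nu$ cannot be dropped from the first conclusion, because the CR orbits can spiral, as in the classical examples for integrable forms of index two. Let $n\geq3$ and $Q=|z_1|^2+\cdots+|z_{n-1}|^2-|z_n|^2$, so that $\nu=n-2$. Put $F=Q$ where $Q\geq0$, and
\[
F=\frac{Q}{1-Q\log\left(1+ie^{1/Q}\log|z_n|\right)}\quad\mbox{ where }Q<0 .
\]
Since $|z_n|^2\geq|Q|$ on the second region, $F$ is smooth and $F-Q$ vanishes to infinite order on $\{Q=0\}$. Where $Q<0$, the locally defined CR function $e^{-1/F}-i\log z_n=e^{-1/Q}+\arg z_n$ is real, so $M$ is nowhere minimal. By \eqref{Levi bound}, every smooth real CR function is constant along the level sets of this function. These meet the $z_n$-axis in spirals tending to $0$, so every such function is constant on that axis and none has the form $Q+O(|z|^3)$.

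We do not know whether the Levi-flat filling always exists when $n\geq3$ and $|\nu|=n-2$. Nor does our argument treat smooth germs that violate one of the other hypotheses of Theorem \ref{smooth theorem}, or those with $n=2$ and $\nu=0$, although Proposition \ref{formal prop} flattens all of them formally.
\end{remark}

\end{document}
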